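\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Hil}{\mathcal{H}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Generators of nearly linear degree]{Diameter of classical groups with a generator of nearly linear degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

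\begin{abstract}
Let $G$ be a finite quasisimple classical group of dimension $n$, and let $X$ be a generating set containing an element $g \ne 1$ such that $g-1$ has rank at most $n/(\log\log|G|)^6$. We prove that the Cayley graph of $G$ with respect to $X$ has diameter at most $(\log|G|)^C$, where $C$ is an absolute constant. Thus Babai's conjecture, known for generating sets containing a transvection, holds over a fixed field as soon as one generator fixes pointwise a subspace of codimension $cn/(\log n)^6$. Up to the logarithmic factor, this is the linear analogue of the Babai--Beals--Seress theorem on permutations of small support.

The proof makes no attempt to reduce the rank of $g-1$. We show that large diameter would give $G$ an approximate complex representation of dimension at most $(\log|G|)^7$, and we shrink commutators in that representation.
\end{abstract}

\maketitle

\section{Introduction}

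This paper concerns Babai's conjecture \cite[Conjecture~1.7]{BS} for classical groups of large rank. If $X$ generates a finite group $G$, write $\ell_X(g)$ for the length of a shortest word in $X\cup X^{-1}$ representing $g$, and $\ell_X(G)=\max_{g}\ell_X(g)$ for the \emph{diameter}. The conjecture is that $\ell_X(G)\le(\log|G|)^{O(1)}$ whenever $G$ is nonabelian and simple.

For groups of Lie type of bounded rank this is a theorem of Helfgott \cite{Hel}, Breuillard--Green--Tao \cite{BGT} and Pyber--Szab\'o \cite{PSz}. For alternating groups, Helfgott and Seress \cite{HS} proved a quasipolynomial bound. For a classical group of dimension $n$ over a field of order $q$, Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ}, improving on Biswas and Yang \cite{BY}, obtained $q^{O(n(\log n)^2)}$. Better bounds are available in large characteristic \cite{BDH} and for random generators \cite{EJ}. The introduction of \cite{EMST} gives a recent account.

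The \emph{degree} $\deg g$ of a linear map $g$ is the rank of $g-1$, and the degree of a permutation is the number of points it moves. A programme of Pyber, described in \cite{E}, splits the conjecture into three tasks, each to be carried out with words of polylogarithmic length:
\begin{enumerate}
\item from arbitrary generators, reach a nontrivial element of degree at most $(1-\eps)n$;
\item from such an element, reach one of least degree;
\item from an element of least degree, reach the whole group.
\end{enumerate}
For $A_n$ the third task is trivial. The second was done by Babai, Beals and Seress \cite{BBS} for degree slightly less than $n/3$, and by Bamberg et al.\ \cite{BGHHSS} for degree $0.63n$. For classical groups even the third task is difficult. Following work of Halasi \cite{Hal} and Garonzi--Halasi--Somlai \cite{GHS}, it was completed for the groups generated by transvections in \cite{E}.

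\begin{theorem}[Eberhard \cite{E}]\label{thm:transvection}
Let $G$ be $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, or $\mathrm{O}^\pm_n(q)$ with $q$ even. If $X$ generates $G$ and contains a transvection, then $\ell_X(G)\le(n\log q)^{O(1)}$.
\end{theorem}

The method of \cite{BBS} does not carry over to the second task for classical groups. Two permutations of small degree in general position have nearly disjoint supports, so their commutator has much smaller degree. Two linear maps of small degree $k$ in general position have a commutator of degree $2k$. Our main theorem nevertheless disposes of the second and third tasks together, in a range that falls short of linear by only a power of $\log\log|G|$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a quasisimple group among
\[
\SL_n(q),\quad \SU_n(q),\quad \Sp_n(q),\quad \Omega^\pm_n(q)\ \ (n\text{ even}),\quad \Omega_n(q)\ \ (nq\text{ odd}).
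\]
Let $X$ be a generating set for $G$ containing an element $g\ne1$ with
\begin{equation}\label{eq:hyp}
\deg g\le\frac{n}{(\log\log|G|)^6}.
\end{equation}
Then $\ell_X(G)\le(\log|G|)^C$.
\end{theorem}

Since $G$ is perfect, any lift of a generating set of $G/Z(G)$ generates $G$, so the theorem applies equally to the simple classical groups. It covers all characteristics, and it includes the groups $\Omega$, which were left open in \cite{E}. Adjoining an element to $X$, and using $|G|\le q^{2n^2}$, gives the following.

\begin{corollary}\label{cor:reduction}
For every $A>0$ there is $c>0$ such that the following holds. Let $G$ be as in Theorem~\ref{thm:main}, with $\log q\le n^A$. For every generating set $X$ and every $g\ne1$ of degree at most $cn/(\log n)^6$,
\[
\ell_X(G)\le(\log|G|)^C\,\ell_X(g).
\]
\end{corollary}

For these groups Babai's conjecture is therefore equivalent to the existence of one nontrivial element of polylogarithmic length and degree at most $cn/(\log n)^6$. We do not prove that such an element always exists, and our method does not reach degree $\eps n$ for a constant $\eps$. Note also that no $g \ne 1$ satisfies \eqref{eq:hyp} when $q$ is doubly exponential in a suitable power of $n$, so in that range Theorem~\ref{thm:main} does not contain Theorem~\ref{thm:transvection}.

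Here is an outline of the proof. If the diameter is large, then some unitary representation without fixed vectors has an almost invariant vector. We smooth this vector and show that its nearby translates lie very close to an almost invariant subspace of dimension at most $(\log|G|)^7$ (Section~\ref{sec:vectors}). This step holds in any finite group. It is modelled on the proofs of Gromov's theorem by Kleiner \cite{Kl}, Shalom--Tao \cite{ST} and Ozawa \cite{Oz}, but the dimension must here be polynomial in the \emph{logarithm} of the size of a ball.

In a complex representation commutators do shrink, as in the proof of Jordan's theorem by Bieberbach and Frobenius (see \cite{BG}), provided there is an element near the identity to start from. We get one from \eqref{eq:hyp}. Elements of small degree are rare in every ball, so they have large centralizers, and this produces a long system of short elements in which $h_i$ commutes with $g_j$ exactly when $i\ne j$ (Section~\ref{sec:counting}). In a representation of small dimension one of the nontrivial commutators in such a system must be close to the identity on average. An iteration in the spirit of \cite{BBS} then gives a short noncentral element that is close to the identity in operator norm (Section~\ref{sec:shrinking}). From it we build a new generating set that moves a new unit vector half as far as before. Repeating this yields a fixed vector, which is a contradiction (Section~\ref{sec:diameter}).

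We use neither Theorem~\ref{thm:transvection} nor the bounded-rank case of the conjecture. The only deep input is a fixed point ratio bound of Liebeck and Saxl.

\subsection*{Conventions}
Throughout, $G$ is as in Theorem~\ref{thm:main}, $V$ is its natural module, and
\[
L=\log|G|,\qquad \lambda=\log L,\qquad k=2n/\lambda^6 .
\]
We may assume that $L$ exceeds any given absolute constant. By \eqref{eq:hyp} we then have $\lambda^6\le n\le L$. The module $V$ is absolutely irreducible, and $Z(G)$ consists of at most $n$ scalars.

We put $a^x=x^{-1}ax$ and $[a,b]=a^{-1}b^{-1}ab$. Degree is subadditive and invariant under conjugation and inversion, so $\deg[a,b]\le2\deg b$. An element is \emph{small} if it is nontrivial and has degree at most $k$. Small elements are noncentral, and so are nontrivial commutators with them, since they have degree less than $n$. When a generating set $Y$ is understood, $|x|$ denotes word length, either in $G$ or in the free group $F(Y)$. A word is \emph{noncentral} if its value in $G$ is.

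\section{Conjugates and commutators}

Let $Y$ generate $G$. The first lemma is the familiar chain argument going back to Milnor (cf.~\cite[Section~3]{EMST}).

\begin{lemma}\label{lem:milnor}
If $a$ is noncentral, the conjugates $a^x$ with $|x|\le2L$ generate $G$. In particular, if $b$ is also noncentral, then $[b,a^x]$ is noncentral for some $x$ with $|x|\le2L$.
\end{lemma}

\begin{proof}
The subgroups $H_i=\langle a^x:|x|\le i\rangle$ increase, so $H_i=H_{i+1}$ for some $i\le\log_2|G|\le2L$. Then $H_i$ is normal and noncentral, so it equals $G$. The second statement holds because $G/Z(G)$ has trivial centre.
\end{proof}

We also need one conjugate that fails to commute with many given elements. The proof uses a linear form of escape from subvarieties \cite{EMO,Hel}.

\begin{lemma}\label{lem:escape}
Let $c,b_1,\dots,b_R\in G$ be noncentral. There is $y$ with $|y|\le n^{4R}$ such that $[c^y,b_i]$ is noncentral for at least $R/3$ indices $i$.
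\end{lemma}

\begin{proof}
By Liebeck and Saxl \cite[Theorem~1]{LS}, a nonidentity element of a simple group of Lie type over a field of order $q$ fixes a proportion at most $4/(3q)\le2/3$ of the points in any primitive action, apart from exceptions of dimension at most $6$. Passing to a maximal block system extends this to all nontrivial transitive actions. Apply it to the action of $G/Z(G)$ on the conjugacy class of $cZ(G)$. For uniformly random $y\in G$, each $[c^y,b_i]$ is noncentral with probability at least $1/3$. Hence there are a set $I$ of at least $R/3$ indices and an element $y\in G$ that works for all $i\in I$.

Let $\Ad$ be the conjugation action of $G$ on $\End(V)$, whose kernel is $Z(G)$. The elements $y$ that work for all $i\in I$ are those with $f(y)\neq0$, where
\[
f(y)=\bigotimes_{i\in I}\big(\Ad(c^y)\Ad(b_i)-\Ad(b_i)\Ad(c^y)\big).
\]
Now $f(y)$ is a linear function of $y^{-1}v$, where $v=\Ad(c)^{\otimes|I|}$ lies in the $G$-module $\End(\End V)^{\otimes|I|}$, of dimension at most $n^{4R}$. The span of $\{y^{-1}v:|y|\le t\}$ increases strictly with $t$ until it contains the whole orbit of $v$. So $f(y)\ne0$ for some $y$ with $|y|\le n^{4R}$.
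\end{proof}

\section{Counting elements of small degree}\label{sec:counting}

Let $Y$ generate $G$, let $B(t)$ be the ball of radius $t$, and put $\Gamma(t)=\log|B(t)|$. We show that elements of degree at most $k$ are rare in $B(t)$. This plays the role of a Larsen--Pink inequality \cite{LP}, but it loses nothing that is exponential in $n$. Set
\[
r=\lceil3\lambda\rceil,\qquad m=\lceil\lambda^{7/3}\rceil,
\]
so that $n2^{-r}\le1/L$ and $rm^2k\le n/4$.

Since $|G|=e^L$, there is $t_0\le L^4$ with $|B(t_0+1)|\le(1+1/(5n^2))|B(t_0)|$. Write $B_0=B(t_0)$. If $x$ is uniform in $B_0$ and $y\in Y \cup Y^{-1}$, then the laws of $x$ and $yx$ are within $1/(5n^2)$ in total variation.

\begin{lemma}\label{lem:spread}
Let $E_1,\dots,E_r$ be random subspaces of dimension at most $n/4$, all in $V$ or all in $V^*$. Let $x_1,\dots,x_r$ be uniform in $B_0$, and suppose that all these random variables are independent. Then $\bigcap_jx_jE_j\ne0$ with probability at most $1/L$.
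\end{lemma}

\begin{proof}
We write the proof for $V$; it uses only irreducibility. Fix a subspace $E$ of dimension at most $n/4$, let $x$ be uniform in $B_0$, and define
\[
\phi(U)=\E\dim(U\cap xE)-\frac{\dim U}{2}+\frac{(\dim U)^2}{8n}\qquad(U\le V).
\]
Let $U$ maximize $\phi$, and suppose that $U'=yU\ne U$ for some $y\in Y$. Then $\phi(U')\ge\phi(U)-1/(5n)$. The first term of $\phi$ is supermodular and the second is modular. Also $\dim(U+U')=\dim U+i$ and $\dim(U\cap U')=\dim U-i$ for some $i\ge1$. Therefore
\[
\phi(U+U')+\phi(U\cap U')\ge\phi(U)+\phi(U')+\frac1{4n}>2\phi(U),
\]
which is impossible. So $U$ is $G$-invariant. As $\phi(V)<0=\phi(0)$, we conclude that $\phi\le0$, and hence $\E\dim(U\cap xE)\le\frac12\dim U$ for every $U$. Applying this $r$ times, the expected dimension of $\bigcap_jx_jE_j$ is at most $n2^{-r}\le1/L$.
\end{proof}

For $E\le V$ let $G_E=\{c\in G:\im(c-1)\le E\}$. This is a subgroup, and $xG_Ex^{-1}=G_{xE}$, $G_E\cap G_{E'}=G_{E\cap E'}$ and $G_EG_{E'}\subseteq G_{E+E'}$.

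\begin{lemma}\label{lem:subspace}
If $t\ge L^4$ and $m\dim E\le n/4$, then $\log|B(t)\cap G_E|\le(r/m)\Gamma(3mt)$.
\end{lemma}

\begin{proof}
Let $\CC=B(t)\cap G_E$. For $0\le i\le m$ we construct a subspace $E_i$ of dimension at most $i\dim E$ and a set $\CC_i\subseteq B(3it)\cap G_{E_i}$ with $|\CC_i|\ge|\CC|^{i/r}$. The case $i=m$ proves the lemma.

Start with $E_0=0$ and $\CC_0=\{1\}$. Given $E_i$ and $\CC_i$, Lemma~\ref{lem:spread} provides $x_1,\dots,x_r\in B_0$ such that the subgroups $G_{x_jE_i}$ intersect trivially. So for some $x\in\{x_1,\dots,x_r\}$ the set $\CC$ meets at least $|\CC|^{1/r}$ left cosets of $G_{xE_i}$. Take $E_{i+1}=E+xE_i$ and $\CC_{i+1}=\CC\cdot x\CC_ix^{-1}$.
\end{proof}

Below, $\HH$ and $\II$ denote Shannon entropy and mutual information.

\begin{lemma}\label{lem:count}
If $t\ge L^4$, then
\[
\log|\{c\in B(t):\deg c\le k\}|\le(2r/m)\Gamma(3mt)+2.
\]
\end{lemma}

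\begin{proof}
Let $\CC$ be the set in question and let $\beta=(r/m)\Gamma(3mt)$. Define random elements $v_0=1$ and $v_{i+1}=c\cdot xv_ix^{-1}$ for $i<m$, where at each step $c\in\CC$ and $x\in B_0$ are uniform and independent of each other and of $v_i$. Then $|v_i|\le3it$ and $\deg v_i\le ik$. Moreover
\begin{equation}\label{eq:increment}
\HH(v_{i+1})=\II(c;v_{i+1})+\HH(xv_ix^{-1})\ge\II(c;v_{i+1})+\HH(v_i).
\end{equation}

To bound the mutual information, take copies $w_1,\dots,w_r$ of $xv_ix^{-1}$, independent of each other and of $c$, and put $u_j=cw_j$. The annihilator of $\Fix(w_j)$ in $V^*$ is a random translate of a subspace of dimension at most $n/4$. By Lemma~\ref{lem:spread}, with probability at least $1-1/L$ the spaces $\Fix(w_j)$ span $V$. Since $c$ agrees with $u_j$ on $\Fix(w_j)$, in that event
\[
c\in G_E,\qquad\text{where } E=\sum_j\im(u_j-1).
\]
The space $E$ is determined by $u_1,\dots,u_r$ and has dimension at most $rmk$, so Lemma~\ref{lem:subspace} applies to it. Thus
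\[
\HH(c\mid u_1,\dots,u_r)\le\log2+\beta+L/L\le\beta+2.
\]
The $u_j$ are conditionally independent given $c$, so
\[
r\,\II(c;v_{i+1})\ge\II(c;u_1,\dots,u_r)\ge\log|\CC|-\beta-2.
\]
Summing \eqref{eq:increment} gives $\Gamma(3mt)\ge\HH(v_m)\ge(m/r)(\log|\CC|-\beta-2)$, which is the claim.
\end{proof}

The next proposition is the main consequence of \eqref{eq:hyp}.

\begin{proposition}\label{prop:system}
Let $A\ge1$ be a constant, let $L$ be large in terms of $A$, and put $N=\lceil A\lambda\rceil$. Suppose $Y$ contains a small element. Then there are small elements $g_1,\dots,g_N$ and elements $h_1,\dots,h_N$, all of length at most $L^{4A+15}$, such that $h_i$ commutes with $g_j$ if and only if $i\ne j$.
\end{proposition}

\begin{proof}
Let $g_0\in Y$ be small and let $\mathcal F=\{g_0^x:|x|\le2L\}$. Say that a subset of $\mathcal F$ is \emph{$t$-rigid} if every element of $B(2t)$ that centralizes it is central. By Lemma~\ref{lem:milnor}, $\mathcal F$ is $t$-rigid for all $t$.

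Let $t\ge L^{4A+4}$, and suppose that some $t$-rigid set $\mathcal F'$ has at most $N$ elements. The map $a\mapsto(f^a)_{f\in\mathcal F'}$ on $B(t)$ has fibres of size at most $|Z(G)|\le n$, and each $f^a$ is a small element of $B(3t)$. By Lemma~\ref{lem:count},
\[
\Gamma(t)\le\log n+2N+(2Nr/m)\Gamma(9mt).
\]
On the other hand $\Gamma(t)\ge\min(\log t,L)\ge2(\log n+2N)$. Hence
\begin{equation}\label{eq:growth}
\Gamma(9mt)\ge\frac{m}{4Nr}\Gamma(t)\ge\lambda^{1/4}\Gamma(t).
\end{equation}
Since $1<\Gamma(t)\le L$, inequality \eqref{eq:growth} cannot hold for all of the values $t=\lceil L^{4A+4}\rceil(9m)^i$ with $0\le i<\lceil4\lambda/\log\lambda\rceil$. All these values are at most $2L^{4A+14}$. Fix one for which \eqref{eq:growth} fails.

For this $t$, a minimal $t$-rigid set has more than $N$ elements. Let $g_1,\dots,g_N$ be distinct elements of it. By minimality there is a noncentral $h_i\in B(2t)$ commuting with every element of the set other than $g_i$. By rigidity $h_i$ does not commute with $g_i$.
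\end{proof}

\section{Shrinking in approximate representations}\label{sec:shrinking}

In this section we show that an approximate representation of small dimension cannot keep all short noncentral words away from the identity. We write $\|\cdot\|$ for the operator norm.

\begin{proposition}\label{prop:shrink}
There is an absolute integer constant $b_0$ with the following property. Let $Y$ be a generating set for $G$ containing a small element. Let $\rho:F(Y)\to\U(D)$ be a homomorphism with $D\le L^9$. Assume that $\|\rho(w)-1\|\le1/L$ for every word $w$ of length at most $L^{b_0}$ that is trivial in $G$. Then there is a noncentral word $u$ with $|u|\le L^{b_0}$ and $\|\rho(u)-1\|\le1/L$.
\end{proposition}

Fix $Y$ and $\rho$ as in the statement. After passing to a subset that still generates $G$ and contains a small element, we may assume $|Y|\le3L$.

Let $\tau$ be the normalized trace on $D\times D$ matrices, and let $\|M\|_2^2=\tau(M^*M)$ and $\|M\|_1=\tau(|M|)$. For a word $w$ put
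\[
M^w=\rho(w)^{-1}M\rho(w),\qquad\Delta(w)=(\rho(w)-1)^*(\rho(w)-1),\qquad\theta(w)^2=\tau(\Delta(w)).
\]
One should think of $\Delta(w)$ as the support of $w$ and of $\theta(w)^2$ as its relative size. We have $0\le\Delta(w)\le4$, $\|\Delta(w)\|_2\le2\theta(w)$, $\Delta(w^{-1})=\Delta(w)$ and $\Delta(w^x)=\Delta(w)^x$. From $[a,b]=a^{-1}a^b$ and $[a,b]^{-1}=[b,a]$ we get
\begin{equation}\label{eq:support}
\Delta([a,b])\le2\Delta(a)+2\Delta(a)^b,\qquad\Delta([a,b])\le2\Delta(b)+2\Delta(b)^a.
\end{equation}
For unitary operators $P,Q$ and any vector $v$,
\begin{equation}\label{eq:commutator}
\|([P,Q]-1)v\|=\|(P-1)(Q-1)v-(Q-1)(P-1)v\|.
\end{equation}
Since $\rho(a)-1$ and $\rho(b)-1$ are normal, it follows that
\begin{equation}\label{eq:overlap}
\theta([a,b])^2\le4\tau(\Delta(a)\Delta(b)).
\end{equation}

We use two standard inequalities. If $M,M'$ are Hermitian and $f$ is $1$-Lipschitz, then $\|f(M)-f(M')\|_2\le\|M-M'\|_2$. If $M,M'\ge0$, then $\|M^{1/2}-M'^{1/2}\|_2^2\le\|M-M'\|_1$ (Powers--St\o rmer \cite{PSt}).

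Fix $\delta=10^{-4}$ and $K=200\delta^{-6}$.

\subsection{An element of small support}

The following lemma is close in spirit to Nayak's bound for quantum random access codes \cite{Nay}. It is the only place where we use the assumption that $\rho$ respects the relations of $G$.

\begin{lemma}\label{lem:helper}
There is an absolute constant $b_1\ge2$ such that the following holds, provided $b_0\ge b_1$. Let $S$ be a matrix with $\|S\|_2\le\theta$ and $\|S^w-S\|_2\le\delta\theta$ whenever $|w|\le L^{b_1}$. Then there is a noncentral word $u$ with $|u|\le L^{b_1}$ and $\|(\rho(u)-1)S\|_2\le5\delta\theta$.
\end{lemma}

\begin{proof}
Take words $g_1,\dots,g_N$ and $h_1,\dots,h_N$ as in Proposition~\ref{prop:system}, with $A$ a large absolute constant, and let $b_1=4A+16$. The quadratic forms $Q_i(M)=\|M^{g_i}-M\|_2^2$ are given by operators between $0$ and $4$ on a Hilbert space of dimension $D^2$. By the matrix Hoeffding inequality \cite[Theorem~1.3]{Tr}, the average of $j$ independent samples from these operators differs from their mean by more than $\delta^2$ in norm with probability at most $2D^2\exp(-j\delta^4/128)$. If $A$ is large enough, there is therefore a multiset $I$ of at most $N/2$ indices such that
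\begin{equation}\label{eq:sample}
\frac1N\sum_{i=1}^NQ_i(M)\le\frac1{|I|}\sum_{i\in I}Q_i(M)+\delta^2\|M\|_2^2\qquad\text{for all }M.
\end{equation}

Let $a=\prod_{i\notin I}h_i$. In $G$, the element $a$ commutes with $g_i$ if and only if $i\in I$. Put $M=\rho(a)S$. For $i\in I$ we have $\|\rho(a)^{g_i}-\rho(a)\|\le1/L\le\delta$, so $Q_i(M)\le4\delta^2\theta^2$. The left side of \eqref{eq:sample} is therefore at most $5\delta^2\theta^2$, and some $i\notin I$ has $Q_i(M)\le10\delta^2\theta^2$.

Let $u=[a,g_i]$ for this $i$. It is noncentral, being a nontrivial commutator with a small element, and
\[
\|(\rho(u)-1)S\|_2=\|(\rho(a)^{g_i}-\rho(a))S\|_2\le\|M^{g_i}-M\|_2+\|S^{g_i}-S\|_2\le5\delta\theta.\qedhere
\]
\end{proof}

\subsection{Averaging}

Call a word \emph{short} if its length is at most $2L^{b_1}$, and let $T=\lceil L^{2b_1+2}\rceil$. For a symmetric, finitely supported probability measure $\nu$ on $F(Y)$, put $\Psi_\nu M=\sum_w\nu(w)M^w$. This operator is a self-adjoint contraction for $\|\cdot\|_2$, and it preserves trace and positivity.

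\begin{lemma}\label{lem:average}
For each word $h$ there is such a measure $\nu$, supported on words of length at most $\max(|h|,T)$, for which
\[
\|(\Psi_\nu^KM)^w-\Psi_\nu^KM\|_2\le5K^{-1/2}\|M\|_2
\]
for all $M$, whenever $w$ is short or $w=h^{\pm1}$. If $w$ is short, then also $\|\Psi_\nu^K(M^w-M)\|_2\le5K^{-1/2}\|M\|_2$.
\end{lemma}

\begin{proof}
If $\mu$ is symmetric and $\mu(1)\ge1/2$, then $\Psi_\mu$ has spectrum in $[0,1]$, so
\begin{equation}\label{eq:dirichlet}
\sum_w\mu(w)\|(\Psi_\mu^tM)^w-\Psi_\mu^tM\|_2^2=2\langle(1-\Psi_\mu)\Psi_\mu^{2t}M,M\rangle\le\|M\|_2^2/t.
\end{equation}
Let $\mu$ give mass $1/2$ to $1$ and mass $1/(4|Y|)$ to each element of $Y\cup Y^{-1}$, and let $\Phi=\Psi_\mu^T$. By \eqref{eq:dirichlet} and the triangle inequality, for short $w$,
\[
\|(\Phi M)^w-\Phi M\|_2\le|w|(4|Y|/T)^{1/2}\|M\|_2\le K^{-1/2}\|M\|_2.
\]

Now let $\nu$ be the mixture of the point mass at $1$, the measure $\mu^{*T}$, and the point masses at $h$ and $h^{-1}$, with weights $\frac12,\frac14,\frac18,\frac18$. Put $M'=\Psi_\nu^KM$. By \eqref{eq:dirichlet} for $\nu$,
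\[
\|M'^{\,h^{\pm1}}-M'\|_2\le(8/K)^{1/2}\|M\|_2,\qquad\|\Phi M'-M'\|_2\le2K^{-1/2}\|M\|_2.
\]
For short $w$, replacing $M'$ by $\Phi M'$ gives $\|M'^{\,w}-M'\|_2\le(2+2+1)K^{-1/2}\|M\|_2$. The last assertion follows by taking adjoints.
\end{proof}

\subsection{Halving the support}

\begin{lemma}\label{lem:halve}
There is an absolute constant $C_1$ such that for every noncentral word $h$ there is a noncentral word $h'$ with
\[
|h'|\le C_1(|h|+L^{C_1}),\qquad\theta(h')^2\le\theta(h)^2/2.
\]
\end{lemma}

\begin{proof}
Write $\theta=\theta(h)$, which we may assume positive, and $\Delta=\Delta(h)$. Let $\nu$ be given by Lemma~\ref{lem:average} and write $\Psi=\Psi_\nu$. We take two commutators. The first produces a word whose random conjugates hardly overlap. The second uses this to reduce $\theta$.

\emph{Step 1.} Let $\bar\Delta=\Psi^{2K}\Delta$, and let $\Pi$ be the positive part of $\bar\Delta-\delta^2$. Since $\tau(\bar\Delta)=\theta^2$, we have $\tau(\Pi)\le\theta^2$, and $\Pi$ has rank at most $D\theta^2/\delta^2$. If $w$ is short or $w=h^{\pm1}$, then $\|\Pi^w-\Pi\|_2\le\|\bar\Delta^w-\bar\Delta\|_2\le10K^{-1/2}\theta$. By Cauchy--Schwarz,
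\begin{equation}\label{eq:Pi}
\|\Pi^w-\Pi\|_1\le(2\theta^2/\delta^2)^{1/2}\cdot10K^{-1/2}\theta=\delta^2\theta^2.
\end{equation}
By the Powers--St\o rmer inequality, Lemma~\ref{lem:helper} applies to $S=\Pi^{1/2}$. It gives a noncentral word $u$ with $|u|\le L^{b_1}$ and $\tau(\Delta(u)\Pi)\le25\delta^2\theta^2$.

By Lemma~\ref{lem:milnor} there is $x$ with $|x|\le2L$ such that $h_1=[h,v]$ is noncentral, where $v=u^x$. Note that $v$ is short. Using \eqref{eq:Pi} once for $x^{-1}$ and once for $h^{-1}$,
\[
\tau(\Delta(v)\Pi)\le29\delta^2\theta^2,\qquad\tau(\Delta(v)^h\Pi)\le33\delta^2\theta^2.
\]
Put $\Delta_1=\Delta(h_1)$. The two inequalities in \eqref{eq:support} give $\tau(\Delta_1)\le4\theta^2$, whence $\|\Delta_1\|_2\le4\theta$, and $\tau(\Delta_1\Pi)\le124\delta^2\theta^2$. As $\bar\Delta\le\Pi+\delta^2$, we get $\tau(\Delta_1\bar\Delta)\le128\delta^2\theta^2$.

Finally, $\Delta_1\le2\Delta+2\Delta^v$, and by the last assertion of Lemma~\ref{lem:average} we have $\|\Psi^{2K}(\Delta^v-\Delta)\|_2\le10K^{-1/2}\theta$. Therefore
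\begin{equation}\label{eq:spread}
\|\Psi^K\Delta_1\|_2^2=\tau(\Delta_1\Psi^{2K}\Delta_1)\le4\tau(\Delta_1\bar\Delta)+80K^{-1/2}\theta^2\le513\delta^2\theta^2.
\end{equation}

\emph{Step 2.} Let $R=\delta^{-2}$, let $x_1,\dots,x_R$ be independent with law $\nu^{*K}$, and put $\Sigma=R^{-1}\sum_i\Delta_1^{x_i}$. By \eqref{eq:spread},
\[
\E\|\Sigma\|_2^2\le R^{-1}\|\Delta_1\|_2^2+\|\Psi^K\Delta_1\|_2^2\le529\delta^2\theta^2.
\]
Fix $x_1,\dots,x_R$ with $\|\Sigma\|_2\le23\delta\theta$. For \emph{every} word $y$, \eqref{eq:overlap} gives
\[
\frac1R\sum_{i=1}^R\theta([h_1^y,h_1^{x_i}])^2\le4\tau(\Delta_1^y\Sigma)\le4\|\Delta_1\|_2\|\Sigma\|_2\le368\delta\theta^2.
\]
By Lemma~\ref{lem:escape} we can choose $y$ of length at most $L^{4R}$ so that at least a third of these commutators are noncentral. One of those, say $h'$, has $\theta(h')^2\le1104\delta\theta^2\le\theta^2/2$. Its length is at most $4|h_1|+4L^{4R}+4K\max(|h|,T)$, and $|h_1|\le2|h|+4L^{b_1}$.
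\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shrink}]
Start with a noncentral element of $Y$, for which $\theta^2\le4$, and apply Lemma~\ref{lem:halve} $\lceil\log_2(4L^{11})\rceil$ times. The result is a noncentral word $u$ with $\|\rho(u)-1\|^2\le D\theta(u)^2\le L^{-2}$. Its length is $(2C_1)^{O(\lambda)}L^{C_1}=L^{O(1)}$, and the exponent does not depend on $b_0$. We take $b_0$ to be an integer larger than both this exponent and $b_1$.
\end{proof}

\section{Almost invariant vectors}\label{sec:vectors}

The result of this section holds for an arbitrary finite group $G$, with $L=\log|G|$. The important point is that the bound on $\dim W$ does not depend on the accuracy parameter $b$.

\begin{proposition}\label{prop:lowdim}
Let $b\ge1$ be an integer, let $L$ be large in terms of $b$, and put $M=L^{2b+14}$. Let $Y$ generate $G$, and let $\pi$ be a unitary representation of $G$ on a finite-dimensional space $\Hil$. Suppose $\xi$ is a unit vector with $\|\pi(y)\xi-\xi\|\le\eps$ for all $y\in Y$, where $0<\eps\le L^{-5b-36}$. Then there are a unit vector $\xi'$, a subspace $W\le\Hil$ with $0<\dim W\le L^7$, and a homomorphism $\rho:F(Y)\to\U(W)$ such that
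\begin{enumerate}
\item $\|\pi(y)\xi'-\xi'\|\le M\eps$ for all $y\in Y$;
\item $\pi(x)\xi'$ is within $L^{-b}\eps$ of $W$ whenever $|x|\le L^b$;
\item $\|\pi(w)v-\rho(w)v\|\le|w|L^{-b}M^{-1}\|v\|$ for all $w\in F(Y)$ and $v\in W$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $xv$ for $\pi(x)v$. Put
\[
s=2b+12,\qquad\gamma_i=L^{i-b-2s-10}\quad(0\le i\le s),\qquad\gamma=\gamma_s.
\]
Let $\omega_i$ be the probability measure on $G$ proportional to $e^{-\gamma_i|x|}$. Then $\omega_i(xz)\le e^{\gamma_i|x|}\omega_i(z)$ and $\E_{\omega_i}e^{\gamma_i|x|}\le e^L$. The latter implies $\E_{\omega_i}|x|\le L/\gamma_i$ and $\E_{\omega_i}|x|^2\le(2L/\gamma_i)^2$.

\emph{Smoothing.} Define $\xi_0=\xi$ and $\xi_{i+1}=\sum_x\omega_i(x)x\xi_i$ for $0\le i\le s$, and let $\bar\xi=\xi_{s+1}$. By induction on $i$,
\[
\|\bar\xi-\xi\|\le\E_{\omega_s}\|x\xi_s-\xi\|\le\sum_{i=0}^sL\eps/\gamma_i\le2L\eps/\gamma_0\le1/2.
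\]
Let $\xi'=\bar\xi/\|\bar\xi\|$. For $y\in Y$ we have
\[
y\bar\xi-\bar\xi=\sum_x\big(\omega_s(y^{-1}x)-\omega_s(x)\big)(x\xi_s-\xi),
\]
and $|\omega_s(y^{-1}x)-\omega_s(x)|\le2\gamma\omega_s(x)$. So this vector has norm at most $2\gamma\cdot2L\eps/\gamma_0=4L^{s+1}\eps$. This proves (1).

\emph{Low rank.} Define $A_i:\Hil\to\ell^2(G,\omega_i)$ by $(A_iv)(x)=\langle v,x\xi_i\rangle$. Then $A_{i+1}=T_iA_i$ for $i<s$, where $T_i:\ell^2(G,\omega_i)\to\ell^2(G,\omega_{i+1})$ is given by
\[
(T_if)(x)=\sum_z\omega_i(x^{-1}z)f(z).
\]
The kernel of $T_i$ with respect to $\omega_i$ is at most $e^{\gamma_i|x|}$. By Jensen's inequality, the square of the Hilbert--Schmidt norm of $T_i$ is therefore at most
\[
\E_{\omega_{i+1}}e^{2\gamma_i|x|}\le\big(\E_{\omega_{i+1}}e^{\gamma_{i+1}|x|}\big)^{2/L}\le e^2.
\]
Hence $T_i$ is within $eL^{-3}$, in operator norm, of an operator of rank at most $\lceil L^6\rceil$. Also $A_0$ is within $2L\eps/\gamma_0$ of the rank-one operator sending $v$ to the constant function $\langle v,\xi\rangle$. It follows that $A_s=T_{s-1}\cdots T_0A_0$ is within
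\[
\zeta=(eL^{-3})^s\cdot2L\eps/\gamma_0=2e^sL^{-b-1}\eps
\]
of an operator of rank at most $D=s\lceil L^6\rceil+1\le L^7$. Thus the positive operator
\[
\sigma=A_s^*A_s=\sum_x\omega_s(x)\,(x\xi_s)(x\xi_s)^*
\]
has at most $D$ eigenvalues greater than $\zeta^2$. It satisfies
\begin{equation}\label{eq:sigma}
\bar\xi\bar\xi^*\le\sigma,\qquad e^{-\gamma|x|}\sigma\le\pi(x)\sigma\pi(x)^{-1}\le e^{\gamma|x|}\sigma\quad(x\in G).
\end{equation}

\emph{The subspace.} For one of the $D+1$ numbers $\alpha=\zeta^2(1+1/D)^i$ with $0\le i\le D$, the interval $(\alpha,\alpha(1+1/D)]$ contains no eigenvalue of $\sigma$. Let $W$ be the sum of the eigenspaces for eigenvalues greater than $\alpha$, and let $P$ be the orthogonal projection onto $W$. Then $\dim W\le D$ and $\alpha\le e\zeta^2$. If $|x|\le L^b\le1/\gamma$, then \eqref{eq:sigma} gives
\[
\|(1-P)x\bar\xi\|^2\le e\alpha\le e^2\zeta^2.
\]
This proves (2), and shows that $W\ne0$.

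Let $\varphi=\alpha(\sigma+\alpha)^{-1}$. Its spectrum lies in $[1/2,1]$ on $W^\perp$ and in $[0,1/(2+1/D)]$ on $W$. Let $y\in Y$. Since inversion reverses the order of positive operators, \eqref{eq:sigma} gives $\|\varphi\pi(y)-\pi(y)\varphi\|\le e^\gamma-1\le2\gamma$. So $Q=(1-P)\pi(y)P$ satisfies
\[
2\gamma\ge\|\varphi Q-Q\varphi\|\ge\Big(\frac12-\frac1{2+1/D}\Big)\|Q\|\ge\frac{\|Q\|}{6D}.
\]
Put $\eta=12D\gamma$, so that $\|Q\|\le\eta$. The compression of $\pi(y)$ to $W$ has all singular values in $[\sqrt{1-\eta^2},1]$, so it is within $\eta$ of a unitary operator $\rho(y)$ on $W$. Extend $\rho$ to $F(Y)$. For $v\in W$ we have $\|\pi(y)v-\rho(y)v\|\le2\eta\|v\|$. The same bound follows for $y^{-1}$, by applying this one to $\rho(y)^{-1}v$. Telescoping gives (3), because $2\eta\le L^8\gamma=L^{-b}M^{-1}$.
\end{proof}

\section{Bounding the diameter}\label{sec:diameter}

Let $g\in X$ be as in Theorem~\ref{thm:main}, so that $g$ is noncentral and $\deg g\le k/2$. Let $\pi$ be the left regular representation of $G$ on the functions of mean zero. It has no nonzero fixed vector. Put
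\[
b=2b_0+3,\qquad\eps_0=L^{-5b-36}.
\]

We shall repeatedly replace the generating set by one that moves some unit vector less. Each new set must again contain a small element, and we cannot let its degree double at every step. For this reason we always take the last commutator with the original element $g$, and we keep track of conjugates by powers of $g$.

Say that $(Y,\xi)$ is \emph{$(J,\eps)$-admissible} if $Y$ generates $G$ and contains a small element, $\xi$ is a unit vector, and
\[
\|\pi(y^{g^j})\xi-\xi\|\le\eps\qquad(y\in Y,\ 0\le j\le J).
\]

\begin{lemma}\label{lem:descent}
Let $1\le J\le3L$ and $0<\eps\le\eps_0$. If there is a $(J,\eps)$-admissible pair, then there is a $(J-1,\eps/2)$-admissible pair.
\end{lemma}

\begin{proof}
Let $(Y,\xi)$ be $(J,\eps)$-admissible. Apply Proposition~\ref{prop:lowdim} to $\xi$ and the generating set $Y^*=\bigcup_{j=0}^JY^{g^j}$. We obtain $\xi'$, $W$ and a homomorphism $\rho^*:F(Y^*)\to\U(W)$. Define $\rho_j:F(Y)\to\U(W)$ by $\rho_j(y)=\rho^*(y^{g^j})$, and let $\rho=\bigoplus_{j=0}^J\rho_j$. The dimension of $\rho$ is at most $(J+1)L^7\le L^9$. By Proposition~\ref{prop:lowdim}(3),
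\begin{equation}\label{eq:approx}
\|\pi(w^{g^j})v-\rho_j(w)v\|\le|w|L^{-b}M^{-1}\|v\|\qquad(w\in F(Y),\ v\in W).
\end{equation}
In particular $\rho$ satisfies the hypothesis of Proposition~\ref{prop:shrink}. So there is a noncentral word $u\in F(Y)$ with $|u|\le L^{b_0}$ and $\|\rho(u)-1\|\le1/L$.

By Lemma~\ref{lem:milnor}, some word $u'=[u,u^x]$ with $|x|\le2L$ is noncentral. It has length at most $4|u|+8L$, and $\|\rho(u')-1\|\le2\|\rho(u)-1\|^2$ by \eqref{eq:commutator}. After a bounded number of such replacements we may assume that
\[
\|\rho(u)-1\|\le L^{-b}M^{-1},\qquad|u|=O(L^{b_0}).
\]
Choose once more a noncentral commutator $[u,u^x]$ with $|x|\le2L$, and let $Y_1\subseteq G$ be the set of its conjugates by words of length at most $2L$. Then $Y_1$ generates $G$. Each element of $Y_1$ has the form $[a_1,a_2]$, where $a_1,a_2$ are conjugates of $u$ in $F(Y)$ of length at most $\Lambda=L^{b_0+1}$.

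Fix such $a_1,a_2$ and $0\le j\le J$, and write $P_i=\pi(a_i^{g^j})$. By \eqref{eq:approx},
\[
\|(P_1-1)v\|\le(\Lambda+1)L^{-b}M^{-1}\|v\|\qquad(v\in W).
\]
By parts (1) and (2) of Proposition~\ref{prop:lowdim}, the vector $(P_2-1)\xi'$ has norm at most $\Lambda M\eps$ and lies within $2L^{-b}\eps$ of $W$. Since $\Lambda^2L^{-b}=1/L$, we get
\[
\|(P_1-1)(P_2-1)\xi'\|\le\big(\Lambda(\Lambda+1)+4\big)L^{-b}\eps\le\eps/8.
\]
The same holds with $P_1$ and $P_2$ exchanged. By \eqref{eq:commutator},
\begin{equation}\label{eq:gain}
\|\pi(y^{g^j})\xi'-\xi'\|\le\eps/4\qquad(y\in Y_1,\ 0\le j\le J).
\end{equation}

As $Y_1$ generates $G$, some $y\in Y_1$ does not commute with $g$. Then $z=[y,g]$ is nontrivial and has degree at most $2\deg g\le k$, so it is small. Moreover $z^{g^j}=(y^{g^j})^{-1}y^{g^{j+1}}$, so by \eqref{eq:gain} this element moves $\xi'$ by at most $\eps/2$ when $0\le j\le J-1$. Thus $(Y_1\cup\{z\},\xi')$ is $(J-1,\eps/2)$-admissible.
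\end{proof}

\begin{proposition}\label{prop:kazhdan}
Let $\kappa=\eps_0/(7L)$. Every unit vector $\xi$ satisfies $\|\pi(x)\xi-\xi\|>\kappa$ for some $x\in X$.
\end{proposition}

\begin{proof}
Suppose not, and let $J=\lceil2L\rceil$. For $x\in X$ and $j\le J$, the element $x^{g^j}$ has length at most $2J+1\le7L$ over $X$. Hence $(X,\xi)$ is $(J,\eps_0)$-admissible. Applying Lemma~\ref{lem:descent} $J$ times, we obtain a generating set $Y$ and a unit vector $\xi'$ that is moved by at most $2^{-J}\le1/|G|$ by each element of $Y$. Every element of $G$ has length less than $|G|$ over $Y$, so it moves $\xi'$ by less than $1$. The average of the orbit of $\xi'$ is then a nonzero fixed vector, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B$ be a ball with respect to $X$, with $|B|\le|G|/2$. The function $1_B-|B|/|G|$ has mean zero and squared norm at least $|B|/2$. By Proposition~\ref{prop:kazhdan}, some $x\in X$ satisfies $|xB\setminus B|\ge\kappa^2|B|/4$. So balls grow by a factor of at least $1+\kappa^2/4$ at each step until they contain more than half of $G$. This happens at radius $O(L/\kappa^2)$, and the ball of twice that radius is $G$. Since $\kappa^{-1}=L^{O(1)}$, the theorem follows.
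\end{proof}

\end{document}
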